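\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\mean}[1]{\langle #1\rangle}
\newtheorem{thm}{\sc Theorem}[section]
\newtheorem*{thm*}{\sc Theorem}
\newtheorem*{cor*}{\sc Corollary}
\newtheorem{lem}[thm]{\sc Lemma}
\newtheorem{prop}[thm]{\sc Proposition}
\newtheorem{defn}[thm]{\sc Definition}
\newtheorem{rem}[thm]{\sc Remark}

\title{A sharp area inequality\\for small balls on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $B(o,r)$ be a metric ball in a complete Riemannian surface. We prove that, if $r$ is at most half of the injectivity radius of the surface, then
\[
\Area(B(o,r))\geq \frac{8}{\pi}\,r^2,
\]
with equality only for a round hemisphere. This settles the two-dimensional case of a conjecture going back to Berger. We also obtain the sharp area bound for radii up to the injectivity radius, and the conjectured sharp bound for the first Neumann eigenvalue. The proof compares the area with the integral of a second variation over a Birkhoff annulus.
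\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{\numberline{}Introduction}

In 1976 Berger showed that the area of a small ball on a surface has a lower bound which does not involve the curvature \cite{ber76}. Let $(M,g)$ be a complete connected Riemannian surface without boundary, $\inj(M)$ its injectivity radius, and $B(o,r)$ the open ball with centre $o$ and radius $r>0$. Berger's estimate is
\[
\Area(B(o,r))\geq 2r^2 \qquad\mbox{for } r\leq \inj(M)/2 .
\]
Croke proved estimates of this type in every dimension \cite{cro80}. A long-standing conjecture, which originates in Berger's work, says that the extremal ball is the round hemisphere, see \cite{cro83,ck03,cro09}. For surfaces, it predicts that the constant $2$ can be replaced by
\[
8/\pi=2.546\dots
\]

Several results point in this direction. Berger's isoembolic inequality \cite{ber80} is a sharp statement of the same kind for the total volume of a closed manifold, and Croke obtained sharp bounds for the volume of balls after averaging over the centre \cite{cro84}. For a single ball on a surface, the best general constant known to us is
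\[
(8-\pi)/2=2.429\dots,
\]
due to Croke \cite{cro09}. Chambers, Croke, Liokumovich and Wen reached $8/\pi$ under the stronger hypothesis that $r$ is less than half of the convexity radius \cite{cclw17}. On the other hand, Cossarini and Sabourau showed that the conjecture fails for reversible Finsler metrics with the Holmes--Thompson area, for which the optimal constant is $6/\pi$ \cite{cs24}.

Here we prove the conjecture for all Riemannian surfaces, together with its companion for larger radii.

\begin{thm*}
Let $(M,g)$ be a complete connected smooth Riemannian surface and let $o\in M$.
\begin{enumerate}[(i)]
\item If $0<r\leq\inj(M)/2$, then
\[
\Area(B(o,r))\geq \frac{8}{\pi}\,r^2 .
\]
Equality holds if and only if the ball is a round hemisphere with pole $o$.
\item If $0<r\leq\inj(M)$, then
\[
\Area(B(o,r))\geq \frac{4}{\pi}\,r^2 .
\]
Equality holds if and only if $M$ is the round sphere of diameter $r$.
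\end{enumerate}
\end{thm*}

Statement (ii) says that, on a surface, the isoembolic inequality already holds for every single ball whose radius is the injectivity radius. We deduce (i) from a more general result, Theorem \ref{disc}, which applies to any Riemannian disc without conjugate points, with $r$ the distance from an interior point to the boundary. Its boundary need not be convex and its geodesics need not be minimising.

The following bound was proved in \cite{cclw17} under the convexity hypothesis mentioned above, and is recorded there as a conjecture for the full range of radii.

\begin{cor*}
If $0<r\leq\inj(M)/2$, then the first non-zero Neumann eigenvalue of the Laplacian on $B(o,r)$ satisfies
\[
\mu_1\leq 2\Bigl(\frac{\pi}{2r}\Bigr)^2,
\]
with equality if and only if the ball is a round hemisphere with pole $o$.
\end{cor*}

The plan of the proof resembles that in the work of Abbondandolo, Bramham, Hryniewicz and Salom\~ao on the systolic ratio of the two-sphere \cite{abhs17}. They express the difference between the area and its value in the round model as the Calabi invariant, that is, as the mean of an action function over a Birkhoff annulus. If the area were too small, this mean would be negative, and they deduce that there would be an orbit with negative action, namely a closed geodesic which is too short. Our hypothesis concerns conjugate points rather than lengths. We also use an annulus and a mean value argument, with a second variation of length in place of the action. The fixed point theorem of \cite{abhs17} is then not needed.

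Two other ingredients are classical. Integrating the no-conjugate-point condition over the unit tangent bundle is E.~Hopf's method \cite{hop48}, which Bangert and Emmerich applied to the growth of large balls \cite{be13}. Combining uniformisation with the Cauchy--Schwarz inequality is the method of Loewner and Pu \cite{pu52}. The new ingredient is a test function, depending on both the point and the direction, for which these arguments lose nothing on the hemisphere. The use of the conformal structure is where the proof is Riemannian, as it must be somewhere in view of \cite{cs24}. It is also the reason why we say nothing about higher dimensions.

\medskip

Here is the argument in outline. Let $D$ be the closed ball, $K$ its Gaussian curvature and $\phi_t$ the geodesic flow. The Birkhoff annulus $\Sigma$ consists of the unit vectors at points of $\partial D$ which point into $D$. It carries the form $\omega=\sin y\,dx\wedge dy$, where $x$ is arc length along $\partial D$ and $y$ is the angle with $\partial D$. A vector $v\in\Sigma$ determines a geodesic chord of length $\tau(v)$. Given a function $\Psi$ on the unit tangent bundle which vanishes over $\partial D$, we set
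\[
\sigma(v):=\int_0^{\tau(v)}\bigl(\dot\psi^2-K\psi^2\bigr)\,dt,\qquad \psi(t):=\Psi(\phi_t(v)).
\]
If $\sigma(v)<0$, then the chord contains conjugate points.

We identify $D$ conformally with the unit hemisphere, sending $o$ to the pole, and write $g=e^{2u}g_0$. Let $s$ be the spherical distance from the pole and $\beta$ the angle between a vector and the meridian. Our test function is
\[
\Psi=e^{u}\,\frac{\cos s}{1+\sin s\,|\sin\beta|}.
\]
We shall prove that, for this choice,
\begin{equation}\label{key}
\frac{1}{2\pi}\iint_\Sigma\sigma\,\omega\ \leq\ \Area(D)-\frac{8}{\pi}\,r^2,
\end{equation}
and that the inequality is strict unless $u$ is constant. So if the area were below $8r^2/\pi$, then $\sigma$ would be negative somewhere. This is impossible, because every chord has length at most $2r\leq\inj(M)$.

The computation behind (\ref{key}) takes place on the round hemisphere and occupies Section \ref{sec1}. Section \ref{sec2} applies it to geodesic flows. The corollary is proved in the appendix.

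\section{A family of quadratic forms on the hemisphere}\label{sec1}

Let $H:=\{x\in\R^3\mid |x|=1,\ x_3\geq0\}$ be the closed hemisphere, with its round metric $g_0$. We use polar coordinates $(s,\theta)\in[0,\pi/2]\times\R/2\pi\mathbb{Z}$ about the north pole, so that $x_3=\cos s$ and the area element is $dA_0=\sin s\,ds\,d\theta$. The symbols $\nabla$, $|\cdot|$ and $\Delta=\mathrm{div}\,\nabla$ refer to $g_0$.

Away from the pole, a unit vector $v$ and its positive rotation by a right angle are
\[
v=\cos\beta\ \partial_s+\sin\beta\ \frac{\partial_\theta}{\sin s},\qquad
v^\perp=-\sin\beta\ \partial_s+\cos\beta\ \frac{\partial_\theta}{\sin s}.
\]
On the unit tangent bundle $T^1H$ we have the geodesic vector field $X_0$, the generator $V=\partial_\beta$ of the rotations of the fibres, and the measure $d\mu_0=dA_0\,d\beta$. The mean of a function $F$ over the fibres is denoted by
\[
\mean{F}:=\frac{1}{2\pi}\int_0^{2\pi}F\,d\beta .
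\]

\subsection{The quadratic forms and the test function}

\begin{defn}\label{defQ}
Let $u:H\to\R$ be smooth. For a Lipschitz function $\Psi$ on $T^1H$ we set
\[
Q_u(\Psi):=\int_H\Bigl\langle\bigl(X_0\Psi+du[v^\perp]\,V\Psi\bigr)^2-(1-\Delta u)\,\Psi^2\Bigr\rangle\,dA_0 .
\]
\end{defn}

The geometric meaning of $Q_u$ is explained in Proposition \ref{conformal}. The angular momentum
\[
J(v):=g_0(v,\partial_\theta)=\sin s\,\sin\beta
\]
is a smooth function on $T^1H$, and $X_0J=0$ because $\partial_\theta$ is a Killing field. We define
\begin{equation}\label{defW}
G:=\frac{1}{1+|J|},\qquad W:=G\cos s .
\end{equation}
The function $W$ is Lipschitz on $T^1H$, vanishes over $\partial H$, and is positive over the interior. It is smooth outside the closed null set $\{J=0\}$, and there
\begin{equation}\label{derW}
X_0W=-G\,\sin s\,\cos\beta,\qquad VW=-\mathrm{sign}(J)\,G\,W\sin s\,\cos\beta .
\end{equation}
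In particular,
\begin{equation}\label{boundV}
|VW|\leq W\sin s .
\end{equation}
As functions of $\beta$, both $W$ and $X_0W$ are even, while $VW$ is odd.

\subsection{Means over the fibres}

For $0\leq s<\pi/2$ we set
\[
k(s):=\frac{1-2s/\pi}{\cos s},\qquad a(s):=\mean{(X_0W)^2},\qquad b(s):=\mean{W^2}.
\]
Differentiating $k\cos s=1-2s/\pi$ gives
\begin{equation}\label{odek}
k'\cos s=k\sin s-\frac{2}{\pi}.
\end{equation}

\begin{lem}\label{means}
For $0<s<\pi/2$ the following identities hold:
\begin{enumerate}[(i)]
\item $\mean{G}=k$;
\item $b=k-\frac{2}{\pi}\sin s$;
\item $a=k-1+\frac{2}{\pi}\sin s$;
\item $2\,\mean{X_0W\,(W\cos\beta-VW\sin\beta)}=b\tan s-4a\cot s$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The substitution $t=\tan(\beta/2)$ gives
\[
\mean{G}=\frac{2}{\pi}\int_0^{1}\frac{2\,dt}{1+2t\sin s+t^2}
=\frac{4}{\pi\cos s}\Bigl[\arctan\frac{t+\sin s}{\cos s}\Bigr]_{0}^{1}
=\frac{4}{\pi\cos s}\Bigl(\frac{\pi}{4}+\frac{s}{2}-s\Bigr)=k .
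\]

(ii) At fixed $\beta$ we have $\partial_s(G\sin s)=G^2\cos s$. By (i) and (\ref{odek}),
\[
b=\cos s\,(k\sin s)'=k\cos^2s+\sin s\Bigl(k\sin s-\frac{2}{\pi}\Bigr)=k-\frac{2}{\pi}\sin s .
\]

(iii) At fixed $s$ we have $\partial_\beta(JG)=G^2\sin s\cos\beta$. An integration by parts in $\beta$ yields
\[
a=\mean{\sin s\cos\beta\ \partial_\beta(JG)}=\mean{J^2G}=\mean{G-1+|J|}=k-1+\frac{2}{\pi}\sin s .
\]

(iv) By (\ref{defW}) and (\ref{derW}),
\[
2\,X_0W\,(W\cos\beta-VW\sin\beta)=-\sin s\cos s\,\bigl(2G^2\cos^2\beta-\sin\beta\cos\beta\ \partial_\beta(G^2)\bigr).
\]
Integrating by parts, $\mean{\sin\beta\cos\beta\ \partial_\beta(G^2)}=-\mean{G^2(2\cos^2\beta-1)}$. So the mean of the above expression is
\[
-\sin s\cos s\,\bigl(4\mean{G^2\cos^2\beta}-\mean{G^2}\bigr).
\]
Since $a=\sin^2s\,\mean{G^2\cos^2\beta}$ and $b=\cos^2s\,\mean{G^2}$, this is the claim.
\end{proof}

\subsection{The value of the quadratic form on the test function}

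The next statement is the analytic core of the paper.

\begin{thm}\label{core}
For every smooth function $u$ on $H$,
\begin{equation}\label{identity}
Q_u(e^uW)=\int_He^{2u}\,dA_0-\frac{2}{\pi}\int_0^{2\pi}\!\!\int_0^{\pi/2}e^{2u}\,ds\,d\theta-R(u),
\end{equation}
where the remainder satisfies
\begin{equation}\label{remainder}
R(u)\geq\int_H b(s)\cos^2s\ e^{2u}\,|\nabla u|^2\,dA_0 .
\end{equation}
In particular $R(u)\geq0$, and $R(u)>0$ unless $u$ is constant.
\end{thm}

\begin{proof}
Set $E:=du[v]\,W+du[v^\perp]\,VW$. For $\Psi=e^uW$ we have
\[
X_0\Psi+du[v^\perp]\,V\Psi=e^u\,(X_0W+E).
\]
Seen as a function on $H$, $b$ is Lipschitz and vanishes on $\partial H$. Green's formula gives
\[
\int_H\Delta u\ e^{2u}\,b\ dA_0=-\int_He^{2u}\bigl(2b\,|\nabla u|^2+b'\,\partial_su\bigr)\,dA_0 .
\]
Therefore
\begin{equation}\label{expand}
Q_u(e^uW)=\int_He^{2u}\Bigl(a-b+2\mean{E\,X_0W}-b'\,\partial_su\Bigr)\,dA_0-R(u),
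\end{equation}
where
\[
R(u):=\int_He^{2u}\,\mean{2W^2|\nabla u|^2-E^2}\,dA_0 .
\]
By the Cauchy--Schwarz inequality and (\ref{boundV}),
\[
E^2\leq|\nabla u|^2\bigl(W^2+(VW)^2\bigr)\leq(1+\sin^2s)\,W^2|\nabla u|^2 .
\]
This proves (\ref{remainder}). The last assertion of the theorem follows, since $b>0$ in the interior of $H$.

It remains to compute the first term in (\ref{expand}). We have
\[
E=\partial_su\,(W\cos\beta-VW\sin\beta)+\frac{\partial_\theta u}{\sin s}\,(W\sin\beta+VW\cos\beta).
\]
The second summand is odd in $\beta$, so it does not contribute to $\mean{E\,X_0W}$. By Lemma \ref{means} (iv),
\[
2\mean{E\,X_0W}-b'\,\partial_su=\Lambda\,\partial_su,\qquad \Lambda:=b\tan s-b'-4a\cot s .
\]
From Lemma \ref{means} (ii) and (\ref{odek}) we find
\[
b\tan s-b'=\Bigl(k\tan s-\frac{2\sin^2s}{\pi\cos s}\Bigr)-\Bigl(k\tan s-\frac{2}{\pi\cos s}-\frac{2}{\pi}\cos s\Bigr)=\frac{4}{\pi}\cos s .
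\]
Together with Lemma \ref{means} (iii), this shows that $\Lambda\sin s=2f(s)$, where
\[
f(s):=2\cos s-2+\frac{4s}{\pi}-\frac{2}{\pi}\sin s\cos s .
\]
This function satisfies
\[
f(0)=f(\pi/2)=0,\qquad f'(s)=\frac{2}{\pi}-2\sin s+\frac{4}{\pi}\sin^2s .
\]
Hence, for each $\theta$,
\[
\int_0^{\pi/2}e^{2u}\,\Lambda\,\partial_su\,\sin s\,ds=\int_0^{\pi/2}\partial_s(e^{2u})\,f\,ds=-\int_0^{\pi/2}e^{2u}f'\,ds .
\]
Finally $a-b=\frac{4}{\pi}\sin s-1$, and so
\[
(a-b)\sin s-f'(s)=\sin s-\frac{2}{\pi}.
\]
Inserting this into (\ref{expand}) we obtain (\ref{identity}).
\end{proof}

\section{The geodesic flow on a Riemannian disc}\label{sec2}

In this section $(D,g)$ is a closed oriented two-disc with a metric which is smooth up to the boundary. We regard it as a domain in a closed surface, so that the geodesic flow $\phi_t$ is defined for all times. We denote its generator by $X$ and the Gaussian curvature by $K$. The flow preserves the Liouville measure $\mu$, which is the product of the area and of the angle measure on the fibres.

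We say that $D$ \emph{has no conjugate points} if no geodesic segment contained in the interior of $D$ has conjugate end-points.

\subsection{The Birkhoff annulus and the Liouville measure}

Let $\gamma:\R/L\mathbb{Z}\to\partial D$ be the positive arc length parametrisation of the boundary, so that $\dot\gamma^\perp$ points inwards. The Birkhoff annulus is
\[
\Sigma:=\{\cos y\ \dot\gamma(x)+\sin y\ \dot\gamma^\perp(x)\mid (x,y)\in\R/L\mathbb{Z}\times[0,\pi]\},
\]
with the form $\omega:=\sin y\,dx\wedge dy$. For $v\in\mathrm{int}(\Sigma)$, let $\tau(v)\in(0,+\infty]$ be the first positive time at which the geodesic with initial velocity $v$ meets $\partial D$. Let $\mathcal T\subset T^1D$ be the set of unit vectors whose geodesic stays in the interior of $D$ for all positive and negative times. This is a flow-invariant Borel set. It is empty for the balls of the main theorem.

The following is Santal\'o's formula. It extends the relation between volume and return time which is used in \cite{abhs17}.

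\begin{prop}\label{santalo}
The function $\tau$ is finite almost everywhere, and every bounded Borel function $F$ on $T^1D$ satisfies
\[
\int_{T^1D}F\,d\mu=\iint_\Sigma\Bigl(\int_0^{\tau(v)}F(\phi_t(v))\,dt\Bigr)\,\omega+\int_{\mathcal T}F\,d\mu .
\]
\end{prop}

\begin{proof}
The map $(v,t)\mapsto\phi_t(v)$ is an injective local diffeomorphism on the open set $\{v\in\mathrm{int}(\Sigma),\ 0<t<\tau(v)\}$. Call its image $\mathcal U$. This map pulls $\mu$ back to $\sin y\,dx\,dy\,dt$. Indeed, this is true at $t=0$ because $\sin y$ is the normal component of $v$, and $\mu$ is invariant. In particular $\iint\tau\,\omega=\mu(\mathcal U)$ is finite, so $\tau$ is finite almost everywhere.

We must check that $\mathcal U\cup\mathcal T$ has full measure. Consider a vector over the interior of $D$ whose geodesic meets $\partial D$ in negative time. It belongs to $\mathcal U$, unless it lies on an orbit through the one-dimensional set $\partial\Sigma$, and these orbits form a null set. Since $\tau<\infty$ almost everywhere, the vectors whose geodesic meets $\partial D$ in negative time but not in positive time form a null set. Applying $v\mapsto-v$, so do those whose geodesic meets $\partial D$ in positive time but not in negative time. All remaining vectors over the interior lie in $\mathcal T$.
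\end{proof}

\subsection{The index function and its mean}

Call a function $\Psi:T^1D\to\R$ \emph{admissible} if it is Lipschitz, vanishes over $\partial D$, and is smooth outside a closed null set.

\begin{defn}
The index function of an admissible $\Psi$ is defined, for $v\in\mathrm{int}(\Sigma)$ with $\tau(v)<\infty$, by
\[
\sigma(v):=\int_0^{\tau(v)}\bigl(\dot\psi(t)^2-K\,\psi(t)^2\bigr)\,dt,\qquad\psi(t):=\Psi(\phi_t(v)),
\]
where $K$ is evaluated along the geodesic. The mean index of $\Psi$ is
\[
I(\Psi):=\frac{1}{2\pi}\int_{T^1D}\bigl((X\Psi)^2-K\Psi^2\bigr)\,d\mu .
\]
\end{defn}

Almost every orbit spends a null set of times in the set where $\Psi$ is not smooth. Hence Proposition \ref{santalo} gives
\begin{equation}\label{meanindex}
2\pi\,I(\Psi)=\iint_\Sigma\sigma\,\omega+\int_{\mathcal T}\bigl((X\Psi)^2-K\Psi^2\bigr)\,d\mu .
\end{equation}

\begin{prop}\label{positive}
If $D$ has no conjugate points, then $I(\Psi)\geq0$ for every admissible $\Psi$.
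\end{prop}

\begin{proof}
We use Jacobi's criterion: along a geodesic segment without conjugate points, $\int(\dot\psi^2-K\psi^2)\,dt\geq0$ for every Lipschitz function $\psi$ vanishing at the end-points.

Let $v\in\mathrm{int}(\Sigma)$ with $\tau(v)<\infty$. The function $\psi(t)=\Psi(\phi_t(v))$ is Lipschitz and vanishes at $0$ and $\tau(v)$. It is therefore an $H^1$-limit of Lipschitz functions with compact support in $(0,\tau(v))$. The criterion applies to these, so $\sigma(v)\geq0$. Thus the first term in (\ref{meanindex}) is non-negative.

For $v\in\mathcal T$ and $T>0$, we apply the criterion on $[0,T]$ to the function $\chi(t)\Psi(\phi_t(v))$, where $\chi(t)=\sin(\pi t/T)$. We integrate the resulting inequality over $\mathcal T$ and use the invariance of $\mathcal T$ and $\mu$. The mixed term disappears because $\int_0^T\chi\dot\chi\,dt=0$, and we are left with
\[
\frac{T}{2}\int_{\mathcal T}\bigl((X\Psi)^2-K\Psi^2\bigr)\,d\mu+\frac{\pi^2}{2T}\int_{\mathcal T}\Psi^2\,d\mu\geq0 .
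\]
Dividing by $T$ and letting $T\to\infty$ shows that the second term in (\ref{meanindex}) is non-negative too.
\end{proof}

\subsection{The mean index and the Riemannian area}

Fix a point $o$ in the interior of $D$. There is a smooth orientation preserving diffeomorphism $h:H\to D$ which maps the pole to $o$ and satisfies
\[
h^*g=e^{2u}g_0
\]
for a function $u$ which is smooth on the closed hemisphere. Indeed, uniformising a slightly larger open disc identifies $D$ conformally with the closure of a smoothly bounded Jordan domain in the plane. The Riemann map of such a domain extends to a smooth diffeomorphism of the closures, by the Kellogg--Warschawski theorem \cite[Theorems 3.5 and 3.6]{pom92}. It remains to compose with a stereographic projection.

We identify $D$ with $H$ through $h$, and $T^1H$ with $T^1D$ through $v\mapsto e^{-u}v$.

\begin{prop}\label{conformal}
Under these identifications, $I(\Psi)=Q_u(\Psi)$ for every admissible $\Psi$.
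\end{prop}

\begin{proof}
Angles are preserved, so $d\mu=e^{2u}\,d\mu_0$. The curvature is $K=e^{-2u}(1-\Delta u)$. The Levi-Civita connections of $g$ and $g_0$ are related by
\[
\nabla^g_YY=\nabla_YY+2\,du[Y]\,Y-|Y|^2\,\nabla u .
\]
So a curve with $g_0$-unit velocity $v$ is a reparametrised $g$-geodesic if and only if $\nabla_vv=du[v^\perp]\,v^\perp$. This means that
\[
X=e^{-u}\bigl(X_0+du[v^\perp]\,V\bigr).
\]
When these three formulas are inserted into $I(\Psi)$, the exponential factors cancel and we get Definition \ref{defQ}.
\end{proof}

We can now prove the inequality announced in (\ref{key}). No assumption on conjugate points is needed for it.

\begin{thm}\label{relation}
Let $r$ be the distance from $o$ to $\partial D$. The function $\Psi=e^uW$ is admissible, and
\[
I(\Psi)\leq\Area(D,g)-\frac{8}{\pi}\,r^2-R(u).
\]
\end{thm}

\begin{proof}
Admissibility was noted after (\ref{defW}). Every meridian of $H$ joins $o$ to $\partial D$, so its $g$-length is at least $r$. By the Cauchy--Schwarz inequality,
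\[
\int_0^{\pi/2}e^{2u}\,ds\geq\frac{2}{\pi}\Bigl(\int_0^{\pi/2}e^{u}\,ds\Bigr)^2\geq\frac{2}{\pi}\,r^2\qquad\mbox{for every }\theta .
\]
Therefore
\[
\frac{2}{\pi}\int_0^{2\pi}\!\!\int_0^{\pi/2}e^{2u}\,ds\,d\theta\geq\frac{8}{\pi}\,r^2 .
\]
Since $\int_He^{2u}\,dA_0=\Area(D,g)$, the conclusion follows from Proposition \ref{conformal} and Theorem \ref{core}.
\end{proof}

\subsection{Proof of the main theorem}

We first treat general discs.

\begin{thm}\label{disc}
Let $(D,g)$ be a Riemannian disc without conjugate points, and let $r$ be the distance from an interior point $o$ to $\partial D$. Then
\[
\Area(D,g)\geq\frac{8}{\pi}\,r^2,
\]
with equality if and only if $D$ is a round hemisphere with pole $o$.
\end{thm}

\begin{proof}
By Proposition \ref{positive} and Theorem \ref{relation},
\[
\Area(D,g)-\frac{8}{\pi}\,r^2\geq R(u)\geq0 .
\]
In the case of equality $R(u)=0$, so $u$ is constant by Theorem \ref{core}. Then $D$ is a round hemisphere with pole $o$. Conversely, a hemisphere of curvature $\rho^{-2}$ has area $2\pi\rho^2$ and $r=\pi\rho/2$, which gives equality.
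\end{proof}

From now on $M$ is a complete connected Riemannian surface.

\begin{lem}\label{ball}
Let $0<r\leq\inj(M)/2$. Then the closure $D$ of $B(o,r)$ is a smooth disc, and every compact geodesic segment in $B(o,r)$ has length less than $2r$. In particular $D$ has no conjugate points, $\mathcal T$ is empty and $\tau\leq2r$.
\end{lem}

\begin{proof}
Since $r<\inj(M)$, the exponential map at $o$ embeds the closed disc of radius $r$. A geodesic segment of length $2r\leq\inj(M)$ is minimising, while any two points of $B(o,r)$ are at distance less than $2r$. So no such segment lies in $B(o,r)$. A segment shorter than $\inj(M)$ does not have conjugate end-points.
\end{proof}

\begin{proof}[Proof of the main theorem]
Statement (i) follows from Lemma \ref{ball} and Theorem \ref{disc}, because the distance from $o$ to the boundary of the ball is $r$.

Now let $r\leq\inj(M)$. Choose a unit vector $v\in T_oM$ and set $o_\pm:=\exp_o(\pm rv/2)$. The geodesic from $o_-$ to $o_+$ through $o$ has length $r$, so it is minimising. Hence the balls $B(o_\pm,r/2)$ are disjoint, and both lie in $B(o,r)$. Applying (i) to each of them,
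\[
\Area(B(o,r))\geq2\cdot\frac{8}{\pi}\Bigl(\frac{r}{2}\Bigr)^2=\frac{4}{\pi}\,r^2 .
\]

Assume that equality holds. Then the two balls are hemispheres of curvature $\pi^2/r^2$, and their union has full measure in $B(o,r)$. By continuity, $K=\pi^2/r^2$ on $B(o,r)$. In geodesic polar coordinates about $o$, the metric is then
\[
dt^2+\frac{r^2}{\pi^2}\sin^2\Bigl(\frac{\pi t}{r}\Bigr)\,d\theta^2,\qquad 0<t<r .
\]
So $\exp_o$ maps the circle of radius $r$ to a single point $q$, and $B(o,r)$ is open and closed in the connected set $M\setminus\{q\}$. Therefore $M=B(o,r)\cup\{q\}$ is a sphere of constant curvature $\pi^2/r^2$. Conversely, this sphere has injectivity radius $r$ and area $4r^2/\pi$. This proves (ii).
\end{proof}

\begin{rem}
On the hemisphere, an argument of this kind can be sharp only if the test function restricts to a Jacobi field on almost every chord. This holds for $\cos s$ times any function on the Birkhoff annulus. Since $|J|=|\cos y|$ there, our choice corresponds to the function $(1+|\cos y|)^{-1}$. It was selected to produce the weight $\sin s-2/\pi$ in (\ref{identity}), which is the difference between the densities of area and of mean radial length.
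\end{rem}

\appendix

\section{The first Neumann eigenvalue of a small ball}

Here we prove the corollary stated in the introduction. The passage from the area to the eigenvalue is not new, see \cite{cro09,cclw17}. We use Croke's Dirichlet estimate \cite{cro80} and the balancing argument of Szeg\H{o} and Hersch \cite{sze54,her70}, and we include the short proofs. Let $D$ be the closure of $B(o,r)$, with $0<r\leq\inj(M)/2$, and let $dA$ be its area element.

\begin{lem}\label{dirichlet}
If $f$ is smooth on $D$ and vanishes on $\partial D$, then
\[
\int_Df^2\,dA\leq\frac{2r^2}{\pi^2}\int_D|df|_g^2\,dA .
\]
\end{lem}

\begin{proof}
By Lemma \ref{ball}, every chord has length at most $2r$. Wirtinger's inequality gives $\int f^2\,dt\leq(2r/\pi)^2\int\dot f^2\,dt$ along each of them. We integrate over $\Sigma$ and apply Proposition \ref{santalo}, with $\mathcal T=\emptyset$. The claim follows, since the mean of $df[v]^2$ over a fibre is $|df|_g^2/2$.
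\end{proof}

\begin{lem}\label{balance}
There is a conformal diffeomorphism $(x_1,x_2,x_3):D\to H$ such that $\int_Dx_1\,dA=\int_Dx_2\,dA=0$.
\end{lem}

\begin{proof}
Identify both $D$ and $H$ conformally with the closed unit disc in $\mathbb{C}$, so that $x_1+ix_2$ becomes $\zeta(z)=2z/(1+|z|^2)$. For $|w|<1$ set
\[
m(w):=\frac{1}{\Area(D)}\int_D\zeta\Bigl(\frac{z+w}{1+\bar wz}\Bigr)\,dA(z).
\]
By dominated convergence, $m$ extends continuously to the closed disc, with $m(w)=w$ for $|w|=1$. Hence $m$ has a zero in the open disc, and this zero gives the required map.
\end{proof}

\begin{proof}[Proof of the corollary]
Take the functions $x_i$ of Lemma \ref{balance}. The Dirichlet integral is conformally invariant, so
\[
\int_D|dx_i|_g^2\,dA=\int_H(1-x_i^2)\,dA_0=\frac{4\pi}{3},\qquad i=1,2,3 .
\]
The functions $x_1$ and $x_2$ have mean zero, and $x_3$ vanishes on $\partial D$. By statement (i) of the main theorem, the variational characterisation of $\mu_1$ and Lemma \ref{dirichlet},
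\[
\frac{8}{\pi}\,r^2\leq\Area(D)=\int_D(x_1^2+x_2^2+x_3^2)\,dA\leq\frac{4\pi}{3}\Bigl(\frac{2}{\mu_1}+\frac{2r^2}{\pi^2}\Bigr).
\]
This is equivalent to $\mu_1\leq\pi^2/(2r^2)$. If equality holds, then $\Area(D)=8r^2/\pi$, so $D$ is a round hemisphere with pole $o$. Conversely, such a hemisphere has $K=\pi^2/(4r^2)$ and $\mu_1=2K=\pi^2/(2r^2)$.
\end{proof}

\end{document}
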